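# The leading principal components of Gaussian data with arbitrary covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fluctuations of the leading sample eigenvalues and eigenvectors of real Gaussian data, with no assumption on the dimension or the covariance. For every sample size we find the order of the variance of the largest eigenvalue, and we show that every covariance can be replaced by a spiked covariance with a dimension-free error. As the sample size grows, all joint limit laws of the top eigenvalues and eigenvector overlaps belong to one compact family, indexed by sequences with $\sum x_j^3\le1$. We deduce a necessary and sufficient condition for Tracy–Widom edge statistics.

## 1. Introduction

Let $X_1,\dots,X_n$ be independent $N(0,\Sigma)$ vectors in $\mathbb R^p$. Let $\Sigma$ have eigenvalues $\lambda_1\ge\dots\ge\lambda_p>0$ and orthonormal eigenvectors $v_j$. Let $W=\sum X_iX_i^T$ have eigenvalues $\ell_1\ge\ell_2\ge\cdots$ and unit eigenvectors $\hat v_i$. Nadler [1] asked how close $(\ell_1/n,\hat v_1)$ is to $(\lambda_1,v_1)$ for given $n$ and $p$, and how these quantities are distributed. He studied one spike over white noise, and located the phase transition for more general noise. We treat arbitrary $\Sigma$.

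Let $\theta\in(0,1/\lambda_1)$ be the unique solution of
$$\sum_j b_j^2=\frac n{\theta^2},\qquad b_j=\frac{\lambda_j}{1-\theta\lambda_j},$$
and put
$$\mu=\frac n\theta+\sum_jb_j,\qquad \sigma^3=\frac n{\theta^3}+\sum_jb_j^3,\qquad x_j=\frac{b_j}\sigma,\qquad q_j=\frac{\lambda_j}{\mu(1-\theta\lambda_j)^2}.$$
Set $x_j=0$ for $j>p$. Note that $\sum q_j=1$. The number $\mu/n$ is the finite-sample form of the edge in [1, (2.24)], and $\sigma$ is El Karoui's scale [2]. We study
$$a_i=\frac{\ell_i-\mu}\sigma,\qquad \psi_{ij}=\frac{\langle\hat v_i,v_j\rangle}{\sqrt{q_j}}.$$

### Previous results

Distributional results are known in separate regimes.

* **Fixed $p$** was treated by Anderson [3].
* **White noise** gives the Tracy–Widom law (Johnstone [4]), whenever $\min(n,p)\to\infty$; see [5].
* **General $\Sigma$** gives Tracy–Widom if $p\asymp n$ and the edge is regular, meaning $\theta\lambda_1\le1-\varepsilon$. This is due to El Karoui [2] for complex data, and to Lee–Schnelli [6] and Knowles–Yin [7] for real data. The recent non-Gaussian extension [8] keeps both assumptions.
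* **Finitely many spikes** give the Baik–Ben Arous–Péché transition [9]. Real critical limits were obtained by Bloemendal–Virág [10], and expressed through an Airy–Green function by Bykhovskaya–Gorin–Sodin [11]. Overlaps away from criticality are treated in [1, 12, 13]. Bao–Wang–Zhu [14] found the critical overlaps for finite-rank deformations of GOE and GUE.

In the determinantal setting, Dimitrov [15] constructed Airy processes with infinitely many summable parameters. The nonasymptotic bounds for arbitrary $\Sigma$ in [16, 17, 18] have errors of order at least $\lambda_1\sqrt n$ for $\ell_1$, while its fluctuations can be of order $\lambda_1n^{1/3}$.

### New results

Unless stated otherwise, $c$ and $C$ denote positive universal constants.

**Theorem 1 (finite samples).** For all $n$, $p$ and $\Sigma$ the following hold.

(a) We have $c\sigma^2\le\operatorname{Var}\ell_1\le C\sigma^2$, and $\mathbb P(|\ell_1-\mu|>t\sigma)\le Ce^{-ct^{1/3}}$ for all $t>0$.

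(b) For $0\le r<p$, put
$$N=\left\lceil\frac{(\sum_{j>r}b_j^2)^3}{(\sum_{j>r}b_j^3)^2}\right\rceil,\qquad \bar b^2=\frac1N\sum_{j>r}b_j^2,\qquad \bar\lambda=\frac{\bar b}{1+\theta\bar b}.$$
Let $\ell_1^*$ and $\mu^*$ correspond to $n$ samples from the spiked covariance $\Sigma^*=\operatorname{diag}(\lambda_1,\dots,\lambda_r,\bar\lambda I_N)$. The Lévy distance between $(\ell_1-\mu)/\sigma$ and $(\ell_1^*-\mu^*)/\sigma$ is at most
$$Cx_{r+1}^c\le C(r+1)^{-c/3}.$$

The sequence $x(n,\Sigma)=(x_j)$ belongs to
$$\Omega=\Big\{x_1\ge x_2\ge\dots\ge0:\ \sum x_j^3\le1\Big\},$$
which is compact under coordinatewise convergence. Put $\tau(x)=1-\sum x_j^3$. Let $\nu(x)=r$ if $\tau(x)=0$ and $x$ has exactly $r<\infty$ nonzero entries, and let $\nu(x)=\infty$ otherwise.

**Theorem 2 (all limit laws).** Fix $k\ge0$. For each $x\in\Omega$ there is a law $\mathbb A_x$ of $\nu(x)$ points $\mathfrak a_1>\mathfrak a_2>\cdots$, marked by vectors $\Psi_i\in\mathbb R^k$ defined up to sign, with the following property. Suppose that $n\to\infty$, that $\Sigma_n$ has any dimension $p_n\ge k$, and that $x(n,\Sigma_n)\to x$. Then, in finite-dimensional distributions,
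$$\big(a_i,\ \pm(\psi_{i1},\dots,\psi_{ik})\big)_{i\le\nu(x)}\Rightarrow(\mathfrak a_i,\pm\Psi_i)_{i\le\nu(x)},$$
and $a_i\to-\infty$ in probability for $i>\nu(x)$.

Every $x\in\Omega$ arises in this way. The distribution function $F_x$ of $\mathfrak a_1$ is continuous, and each $\Psi_{1j}$ is almost surely nonzero.

The laws are constructed in Section 6. Throughout, a GOE matrix has off-diagonal variance $1$ and diagonal variance $2$.

* If $x=0$, the points form the Airy$_1$ process, and the $\Psi_{ij}$ are standard Gaussians, independent of each other and of the points.
* If $\nu(x)=r<\infty$, the points are the eigenvalues of $\sqrt d\,B-d\operatorname{diag}(1/x_j)-(\sum x_j)I$, where $d=\sum x_j^2$ and $B$ is an $r\times r$ GOE matrix. In particular, $x_1\to1$ gives $a_1\Rightarrow N(-2,2)$ and $\langle\hat v_1,v_1\rangle^2/q_1\to1$.
* The other finitely supported $x$ give the limits of critically spiked white models.
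* Infinitely supported $x$ give limits with infinitely many spikes, whose strengths need only be cube-summable.

**Corollary 3 (uniformity in $\Sigma$).** As $n\to\infty$,
$$\sup_{p,\Sigma}\ \sup_t\big|\mathbb P(\ell_1\le\mu+\sigma t)-F_{x(n,\Sigma)}(t)\big|\to0.$$
For each $j$ and $\varepsilon>0$ there are $K,n_0$ such that, for all $n\ge n_0$, $p\ge j$ and $\Sigma$,
$$\mathbb P\big(q_j/K\le\langle\hat v_1,v_j\rangle^2\le Kq_j\big)\ge1-\varepsilon.$$
In particular, $\langle\hat v_1,v_1\rangle\to0$ in probability if and only if $q_1\to0$.

**Theorem 4 (Tracy–Widom criterion).** Let $n\to\infty$, with $\Sigma_n$ arbitrary. Some centering and positive scaling of $(\ell_i)_{i\ge1}$ converges to the Airy$_1$ process in finite-dimensional distributions if and only if $x_1(n,\Sigma_n)\to0$. In that case one may use $\mu$ and $\sigma$.

The condition holds, for any $p$, if $n^{1/3}(1-\theta\lambda_1)\to\infty$. It also holds if the multiplicity of $\lambda_1$ tends to infinity, however slowly.

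The results concern Gaussian data. Theorem 2 comes without a rate, and the necessity in Theorem 4 concerns the joint law of the top eigenvalues.

### Method

We use two tools. The first is a comparison inequality that matches power sums of the $x_j$ and needs no local law. It combines Green function comparison, used to deform $\Sigma$ in [6], with the Lindeberg–Trotter method and the classical device of accompanying Poisson laws.

The second locates the edge by adding one tilted observation. It is an analogue of the exponential identity for stationary last passage percolation [19], and it uses tilting by spherical integrals, as in [20].

The only random matrix limit theorem we quote is the following.

**White Wishart theorem** [5, Theorems 1.3 and 1.4, and Section 3]. *If $\Sigma=I_p$ and $\min(n,p)\to\infty$, then $(a_i)$ converges to the Airy$_1$ process. Its points are distinct and tend to $-\infty$. The largest exceeds $t$ with probability $\exp(-(\frac23+o(1))t^{3/2})$ as $t\to\infty$.*

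## 2. Preliminaries

Rescale $\Sigma$ so that $\sigma=1$. With $\lambda(s)=s/(1+\theta s)$, we have
$$\lambda_j=\lambda(x_j),\qquad \sum x_j^2=n/\theta^2,\qquad \sum x_j^3+n/\theta^3=1.$$
It follows that $n^{1/3}\le\theta\le2\sqrt n$ and $\mu\ge\sqrt n/2$.

Write the Gram matrix of the data as $M=\sum_j\lambda_j\xi_j\xi_j^T$, with independent standard Gaussian $\xi_j\in\mathbb R^n$. The $a_i$ are the eigenvalues of
$$A=M-\mu I=-\frac n\theta I+\sum_j\big(\lambda(x_j)\xi_j\xi_j^T-x_jI\big).\tag{1}$$
For any symmetric $A$, put $G(\zeta)=(\zeta-A)^{-1}$ and $w(\zeta)=\operatorname{Tr}G(\zeta)-\theta$. To the right of the spectrum, $w$ is decreasing and convex.

For $K\ge2$, let $\mathcal D_K=\{|\Re\zeta|\le K,\ 1/K\le\Im\zeta\le K\}$. Suppose $f(\zeta)=\alpha+\int(\zeta-a)^{-1}d\rho(a)$, with $\alpha$ real and $\rho\ge0$. Then
$$\int\frac{d\rho(a)}{|\zeta'-a|^2}+\sum_{l=0}^4|f^{(l)}(\zeta')|\le K^C|f(\zeta)|\qquad(\zeta,\zeta'\in\mathcal D_{4K}).\tag{2}$$
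Indeed, $\int|\zeta-a|^{-2}d\rho=|\Im f(\zeta)|/\Im\zeta$ and $|\zeta-a|\le K^C|\zeta'-a|$. The bound extends to matrix-valued $f$ by polarization.

If $A-A^0$ is positive semidefinite of rank at most $r$, interlacing gives
$$|w-w^0|\le\frac{\pi r}{\Im\zeta}\quad(\Im\zeta>0),\qquad 0\le w-w^0\le\frac r{\zeta-a_1}\quad(\zeta>a_1).\tag{3}$$

Now let $A=A^0+\sum_{j\le r}\lambda(s_j)\xi_j\xi_j^T$. Put
$$\Xi=(\xi_1,\dots,\xi_r),\quad S=\operatorname{diag}(s_j),\quad \Delta=(I+\theta S)^{-1},\quad \mathcal G=\Xi^TG^0\Xi-\theta I.$$
Since $1/\lambda(s)=\theta+1/s$, the Woodbury formula gives
$$G=G^0+G^0\Xi S(I-\mathcal GS)^{-1}\Xi^TG^0,\tag{4}$$
and hence
$$w=w^0+\partial_\zeta\log\det(I-S\mathcal G),\qquad V:=\Delta\Xi^TG\,\Xi\Delta-\theta\Delta=\mathcal G(I-S\mathcal G)^{-1}.\tag{5}$$
For the matrix (1), with $s_j=x_j$, the singular value decomposition of the data shows that for $\ell_i>0$,
$$\operatorname{Res}_{a_i}V_{jj'}=(\ell_i/\mu)\,\psi_{ij}\psi_{ij'}.\tag{6}$$

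## 3. The comparison inequality

Fix $n$, $\theta>0$, a real $n\times k$ matrix $U$, and a real symmetric $k\times k$ matrix $V_*$. For symmetric $A$, put
$$H_A=(w_A,V_A),\qquad V_A=U^TG_AU-V_*.$$
Call $F$ *$K$-admissible* if
$$F(A)=\phi\Big(\int H_A\,d\rho_1,\dots,\int H_A\,d\rho_m\Big),$$
where:

* the $\rho_l$ are measures on $\mathcal D_K$ whose total variations sum to at most $K$;
* $\phi$ is smooth, with derivatives of orders $0,\dots,4$ bounded in norm by $K$;
* $F(A)=0$ whenever $|H_A(\mathrm i)|>K$.

For $s\in[0,1]$, define
$$T_sF(A)=\mathbb E\,F\big(A+\lambda(s)\xi\xi^T-sI\big).$$
These are commuting contractions in the supremum norm. For a finite list $\mathbf s$ in $[0,1]$, write $T_{\mathbf s}=\prod T_{s_j}$ and $P_m(\mathbf s)=\sum s_j^m$. In this section, constants may depend on $k$.

**Proposition 5.** For every $K$-admissible $F$ and all lists $\mathbf s,\mathbf s^*$,
$$\|T_{\mathbf s}F-T_{\mathbf s^*}F\|_\infty\le K^C\Big(\sum_{m=2}^3|P_m(\mathbf s)-P_m(\mathbf s^*)|+P_4(\mathbf s)+P_4(\mathbf s^*)\Big).$$

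*Proof.* For $s=(s_1,s_2)\in[0,\varepsilon]^2$, with $\varepsilon\le1$, let
$$A(s)=A+\sum_{l=1}^2\big(\lambda(s_l)\xi_l\xi_l^T-s_lI\big).$$
We claim that
$$\mathbb EF(A(s))=F(A)+c_2(A)(s_1^2+s_2^2)+c_3(A)(s_1^3+s_2^3)+O(K^C\varepsilon^4)\tag{7}$$
uniformly in $A$, where $|c_2|,|c_3|\le K^C$.

If $|w_A(\mathrm i)|>K^{C_1}$ for a large constant $C_1$, then (2) and (3) give $F(A(s))\equiv0$. So assume $|w_A(\mathrm i)|\le K^{C_1}$. By (2), on $\mathcal D_{4K}$,
$$|w_A|+\|G_A\|_{HS}\le K^C,\qquad \|G_AU\|_{HS}^2\le K^C|V_A(\mathrm i)|.$$
Put $\mathcal G=\Xi^TG_A\Xi-\theta I$, which has mean $w_AI$, and
$$R=2+\sup_{\mathcal D_{3K}}\left(\|\mathcal G\|+\frac{\|\Xi^TG_AU\|}{(1+|V_A(\mathrm i)|)^{1/2}}\right).$$
Moment bounds for Gaussian linear and quadratic forms, with Cauchy's formula, give $\mathbb ER^q\le C_qK^{Cq}$.

For a large constant $C_2$, let $\mathcal E=\{\varepsilon K^{C_2}R^2\le1\}$. Then $\mathbb P(\mathcal E^c)\le K^C\varepsilon^4$, and $\|(I-\mathcal GS)^{-1}\|\le2$ on $\mathcal E$. By (4),
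$$\begin{aligned}w_{A(s)}(\zeta)&=w_A-\operatorname{Tr}\big[S(I-\mathcal GS)^{-1}\mathcal G'\big],\\ V_{A(s)}(\zeta)&=V_A+U^TG_A\Xi\,S(I-\mathcal GS)^{-1}\,\Xi^TG_AU,\end{aligned}\tag{8}$$
where the right sides are evaluated at $\zeta+s_1+s_2$.

By (2) and (8), on $\mathcal E$,
$$|V_{A(s)}(\mathrm i)|\ge K^{-C}|V_A(\mathrm i)|-2K^{-C_2}(1+|V_A(\mathrm i)|),$$
with $C$ independent of $C_2$. Hence, if $|V_A(\mathrm i)|>K^{C_3}$ for a large $C_3$, then $F(A)=0$, and $F(A(s))=0$ on $\mathcal E$. In this case (7) holds with $c_2=c_3=0$.

In the remaining case, (8) bounds all derivatives of $s\mapsto F(A(s))$ of order at most four by $(KR)^C$. The bound holds throughout $[0,\varepsilon]^2$ on $\mathcal E$, and it always holds at $s=0$. So the cubic Taylor remainder is at most $(KR)^C\varepsilon^4$ on $\mathcal E$. Off $\mathcal E$ it is at most $(KR)^C\le(KR)^C(\varepsilon K^{C_2}R^2)^4$.

Finally,
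$$\partial_{s_1}F(A(s))\big|_{s_1=0}=DF(A(0,s_2))[\xi_1\xi_1^T-I]$$
is linear in a centered matrix independent of $\xi_2$. Thus every Taylor coefficient of degree exactly one in $s_1$ has mean zero, and likewise for $s_2$. Taking expectations proves (7).

It follows that
$$(T_s-I)F=s^2c_2+s^3c_3+O(K^Cs^4),\qquad \|(T_s-I)^2F\|_\infty\le K^Cs^4.$$
Each $e^{t(T_s-I)}$, $t\ge0$, is a contraction, and
$$e^{T_s-I}-T_s=\int_0^1(1-t)e^{t(T_s-I)}(T_s-I)^2\,dt.$$
Put $L_{\mathbf s}=\sum_j(T_{s_j}-I)$. All these operators commute, so telescoping gives
$$\|T_{\mathbf s}F-e^{L_{\mathbf s}}F\|_\infty\le K^CP_4(\mathbf s).$$
Differentiating $e^{tL_{\mathbf s}+(1-t)L_{\mathbf s^*}}F$ in $t$ gives
$$\|e^{L_{\mathbf s}}F-e^{L_{\mathbf s^*}}F\|_\infty\le\|(L_{\mathbf s}-L_{\mathbf s^*})F\|_\infty.$$
The expansion of $(T_s-I)F$ completes the proof. ∎

We will apply this to $\mathbf s=(x_j)_{j>r}$, whose power sums we denote by $P_m$. Let $\mathbf s^*$ consist of $N$ copies of $\bar x=(P_2/N)^{1/2}$. Replacing $\mathbf s$ by $\mathbf s^*$ preserves $\sum x_j^2$, so (1) becomes $M^*-\mu^*I$ for a Wishart model with the same $\theta$.

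For $N=\lceil P_2^3/P_3^2\rceil$, this model is $\Sigma^*$. Since $P_2^3/P_3^2\ge1$, we have $\bar x\le P_3/P_2\le x_{r+1}$, $N\bar x^3\ge P_3/\sqrt2$, and
$$0\le P_3-N\bar x^3\le P_3/N\le x_{r+1}^3.$$
Hence $\frac12\le\sigma^*\le1$, and
$$\|T_{\mathbf s}F-T_{\mathbf s^*}F\|_\infty\le K^Cx_{r+1}.\tag{9}$$

## 4. Locating the edge

The function $Z(t)=n/t+\sum_j\lambda_j/(1-t\lambda_j)$ is convex on $(0,1/\lambda_1)$, with minimum $\mu$ at $\theta$. Note that $1/\lambda_1\ge\theta+1$. A direct computation gives
$$Y(\kappa):=Z(\theta-\kappa)-\mu=\kappa^2\left(\sum_j\frac{x_j^3}{1+\kappa x_j}+\frac{n/\theta^3}{1-\kappa/\theta}\right).\tag{10}$$
In particular, $Y\le\frac12$ on $[-\frac12,0]$, and $\kappa/2\le Y(\kappa)\le2\kappa^2$ for $1\le\kappa\le\theta/4$.

### One tilted observation

For $0\le t<1/\lambda_1$, append to each $\xi_j$ an independent coordinate with law $N(0,(1-t\lambda_j)^{-1})$. This amounts to adding an observation $X_0\sim N(0,(\Sigma^{-1}-t)^{-1})$. Call the resulting law $\mathbb P_t$ and the enlarged Gram matrix $\tilde M$. Its minor $M$ has the original law. Let $m$ and $\tilde m$ be the traces of the resolvents of $M$ and $\tilde M$. Interlacing gives
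$$\tilde m(z)-\frac1{z-\tilde\ell_1}\le m(z)\le\tilde m(z)\qquad(z>\tilde\ell_1).\tag{11}$$

For real $z$ and a compact interval $I\subset(0,1/\lambda_1)$, define
$$J_z(I)=\int_{u\in\mathbb R^{n+1},\ |u|^2\in I}e^{-u^T(z-\tilde M)u/2}\,du.$$
This depends only on the spectrum of $\tilde M$. Gaussian integration gives $\mathbb E_0J_z(I)=\int_Ie^{\varphi(t)}dt$, where
$$2\varphi'(t)=Z(t)-1/t-z.$$

Tilting $\mathbb P_0$ by $e^{u^T\tilde Mu/2}$ changes the variance of the $j$th Gaussian vector along $u$ to $(1-|u|^2\lambda_j)^{-1}$. By rotation invariance, tilting by $J_z(I)$ therefore gives the same spectral law as a mixture of the $\mathbb P_t$, $t\in I$. Call this mixture $\mathbb P_{z,I}$. For any other such interval $I'$,
$$\mathbb E_{z,I}\frac{J_z(I')}{J_z(I)}=\frac{\int_{I'}e^\varphi}{\int_Ie^\varphi}.\tag{12}$$

**Lemma 6.** If $[t,t+2h]\subset(0,1/\lambda_1)$ and $0\le t'\le t$, then
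$$\mathbb P(\ell_1\ge z)\le\mathbb P_{t'}(\tilde\ell_1\ge z)\le3\exp\Big(-\frac h2\big(z-\max_{[t,t+2h]}Z\big)\Big).$$
In particular, $\mathbb P_{t'}(\tilde\ell_1\ge\mu+s)\le4e^{-s/8}$ for all $t'\le\theta$.

*Proof.* Let $I=[t,t+h]$. We claim that
$$\tilde\ell_1\ge z\quad\Longrightarrow\quad J_z(I+h)\ge J_z(I)/3.\tag{13}$$
Fix the component of $u$ orthogonal to the top eigenvector, and let $\rho$ be its squared length. The remaining integral is proportional to
$$\int_I\mathbf 1_{y>\rho}\,(y-\rho)^{-1/2}e^{(\tilde\ell_1-z)y/2}\,dy.$$
The exponential is nondecreasing in $y$. For every $\rho$, the integral of $\mathbf 1_{y>\rho}(y-\rho)^{-1/2}$ over $I+h$ is at least $\sqrt2-1$ times its integral over $I$. This proves (13).

Markov's inequality and (12) now give the bound under $\mathbb P_{z,I}$. The set $\{X_0:\|W+X_0X_0^T\|<z\}$ is symmetric and convex. By Anderson's inequality, $\mathbb P_t(\tilde\ell_1\ge z)$ is nondecreasing in $t$, so the bound passes to $\mathbb P_{t'}$. For the last statement, take $t=\theta$ and $h=1/4$. ∎

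**Lemma 7.** Suppose $0<h\le1$, $s\ge10$, $2\le\kappa\le\theta/4$ and $Y(\kappa)\ge4s/h$. With probability at least $1-Ce^{-s/8}$, we have $a_1\le s$ and
$$w\big(Y(\kappa)+2s/h\big)\le-\kappa+4h,\qquad w\big(Y(\kappa)-2s/h\big)\ge-\kappa-4h.$$

*Proof.* Lemma 6 bounds $a_1$. For $y>\tilde\ell_1$, the measure $J_y(\cdot)$ is proportional to the law of $\sum_i\eta_i^2/(y-\tilde\ell_i)$, where the $\eta_i$ are independent standard Gaussians. This law has mean $\tilde m(y)$ and variance $2|\tilde m'(y)|$. It is self-decomposable, hence unimodal [21]. Every unimodal law satisfies $(\text{mean}-\text{mode})^2\le3\,\text{variance}$ [22]. Thus
$$(\tilde m(y)-\text{mode})^2\le6|\tilde m'(y)|.\tag{14}$$

We also use an elementary fact. If a monotone $C^1$ function satisfies $f_+^2\le6|f'|$ on an interval of length $6/h$, then its smaller endpoint value is at most $h$. Indeed, if $f>0$ throughout, then $1/f$ changes by at least $1/h$.

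Put $t=\theta-\kappa$.

*Upper bound.* Take $I=[t,t+h]$ and $z=Z(t)+s/h$. By (12), outside an event of $\mathbb P_{z,I}$-probability $3e^{-s/2}$ we have $J_z(I+h)<J_z(I)/3$. Then $\tilde\ell_1<z$ by (13).

The ratio $J_y(I+h)/J_y(I)$ is nonincreasing in $y$. So for every $y\ge z$, the mode is at most $t+2h$. Apply (14) and the elementary fact to $f=\tilde m-t-2h$. With (11), this gives $m(z+6/h)\le t+3h$.

*Lower bound.* Take $I=[t-h,t]$ and $z=Z(t)-(s+1)/h$. Then $2\varphi'\ge s/h$ on $[t-2h,t]$. By (12) and Lemma 6, outside an event of $\mathbb P_{z,I}$-probability $Ce^{-s/8}$,
$$J_z(I-h)<J_z(I),\qquad \tilde\ell_1<\mu+s\le z-7/h.$$
So for $\tilde\ell_1<y\le z$, the mode is at least $t-2h$. Taking $f=t-2h-\tilde m$ gives $\tilde m(z-6/h)\ge t-3h$. By (11), $m(z-6/h)\ge t-4h$.

Both conclusions concern $M$, which has its original law under each mixture. Monotonicity of $m$ finishes the proof. ∎

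For $80\le\kappa\le\theta/12$, apply Lemma 7 at $\kappa$ and $3\kappa$, with $h=1$ and $s=\kappa/8$. Call the resulting event $\mathcal E_\kappa$. Convexity gives $Y(3\kappa)\ge3Y(\kappa)$, so $\zeta_*=Y(3\kappa)-2s$ exceeds $Y(\kappa)+2s$ by at least $\kappa/2$. Comparing $w$ at these two points shows that on $\mathcal E_\kappa$,
$$a_1<\zeta_*\le18\kappa^2,\qquad |w(\zeta_*)|\le4\kappa,\qquad |w'(\zeta_*)|\le5.\tag{15}$$
Hence $|w(\mathrm i)-w(\zeta_*)|\le C\zeta_*^2|w'(\zeta_*)|\le C\kappa^4$. For $\kappa>\theta/12$, we have trivially $|w(\mathrm i)|\le n+\theta\le C\kappa^3$. Thus, for all $n,p,\Sigma$ and $\kappa\ge1$,
$$\mathbb P\big(|w(\mathrm i)|>C\kappa^4\big)\le Ce^{-c\kappa}.\tag{16}$$

## 5. Proof of Theorem 1

### The tail bound

Lemma 6 gives the upper tail. We show that $\mathbb P(a_1\le-\kappa^3)\le Ce^{-c\kappa}$ for large $\kappa$. We use the standard bound
$$\mathbb P\Big(\sum d_j(\eta_j^2-1)\le-u\Big)\le\exp\Big(-\frac{u^2}{4\sum d_j^2}\Big)\qquad(d_j\ge0).\tag{17}$$
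Fix a large constant $C_0$.

*Case 1: $\theta\le C_0\kappa$.* We have $a_1\ge M_{11}-\mu$. Since $\lambda_j\ge x_j-\theta x_j^2$,
$$\mathbb EM_{11}-\mu\ge-2n/\theta\ge-2\theta^2.$$
Also $\sum\lambda_j^2\le n/\theta^2\le\theta$. Apply (17).

*Case 2: $\theta>C_0\kappa$ and $x_1\le1/(C_0\kappa)$.* By (10), $Y(u)=u^2(1+O(1/C_0))$ on $[0,4\kappa]$. Apply Lemma 7 at the points $j\kappa\pm\kappa/200$, with $h=1$ and $s=\kappa$. With probability at least $1-Ce^{-c\kappa}$,
$$|w(j^2\kappa^2)+j\kappa|\le\kappa/100\qquad(j=1,2,3).$$
The two successive chord slopes then have ratio greater than $3/2$. If $a_1\le-\kappa^3$, however, $|w'|$ varies on $[0,9\kappa^2]$ by a factor of at most $(1+9/\kappa)^2$. These two events are disjoint.

*Case 3: $\theta>C_0\kappa$ and $x_1>1/(C_0\kappa)$.* Put $\zeta_0=-\kappa^3/2$, and work on $\mathcal E_\kappa\cap\{a_1\le-\kappa^3\}$. The chord of $w$ from $Y(\kappa)-\kappa/4$ to $Y(3\kappa)+\kappa/4$ has slope at most $-1/(20\kappa)$. By convexity,
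$$w(\zeta_0)\ge\kappa^2/40-\kappa-4.$$
By (15), $|w'(\zeta_0)|\le9|w'(\zeta_*)|\le45$.

Let $A^0=A-\lambda_1\xi_1\xi_1^T$. By interlacing,
$$a_1^0\le-\kappa^3,\qquad w^0(\zeta_0)\ge\kappa^2/50,\qquad \|G^0(\zeta_0)\|_{HS}^2\le45.$$
But $a_1<\zeta_0$ forces $\xi_1^TG^0(\zeta_0)\xi_1-\theta<1/x_1<C_0\kappa$. Given any $A^0$ with the displayed properties, this has probability at most $e^{-c\kappa^4}$ by (17).

This proves the tail bound, and hence the upper bound on the variance. The lower bound on the variance is proved in Section 7.

### Part (b)

Let $|t|\le K$ and $\delta=K^{-6}/128$. Put
$$f(A)=-\frac1\pi\int_t^{2K}\Im w_A(u+\mathrm i\delta)\,du.$$
If $a_1\in[t,K]$, then $f\ge1/4$. If $a_1\le t-1/K$ and $|w(\mathrm i)|\le K$, then $|\mathrm i-a_i|\le4K^2|u-a_i|$ on the range of integration, so $f\le16\delta K^6=1/8$.

Take smooth cutoffs with values in $[0,1]$: let $\phi=1$ below $1/8$ and $\phi=0$ above $1/4$, and let $\chi=1$ below $1/2$ and $\chi=0$ above $1$. Then $F=\phi(f)\chi(|w(\mathrm i)|/K)$ is $K^C$-admissible, with $k=0$. Combining (9), (16) and the tail bound gives
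$$\mathbb P(\ell_1-\mu\le t-1/K)\le\mathbb P(\ell_1^*-\mu^*\le t)+C/K+K^Cx_{r+1}.$$
The same holds with the models exchanged, by (2) and $\frac12\le\sigma^*\le1$. The tail bound covers $|t|>K$. Choose $K=\max(2,x_{r+1}^{-c})$ with $c$ small. ∎

## 6. Construction of the limits

Consider scalar or matrix-valued holomorphic functions on the upper half-plane with nonpositive imaginary part, under locally uniform convergence. The sets $\{|f(\mathrm i)|\le K\}$ are compact. Convergence implies vague convergence of the representing measures. It also extends to the real axis to the right of their supports.

By (16) and Lemma 6, $w$ is tight and $a_1$ is tight from above. Every subsequential limit has the Herglotz representation
$$w(\zeta)=\alpha-\beta\zeta+\sum_i\Big(\frac1{\zeta-a_i}+\frac{a_i}{1+a_i^2}\Big).\tag{18}$$
Here $\beta=-\lim_{\zeta\to+\infty}w(\zeta)/\zeta\ge0$. The poles are listed with multiplicity, are bounded above, and satisfy $\sum(1+a_i^2)^{-1}<\infty$.

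Suppose $n\to\infty$ and $x(n,\Sigma_n)\to x$. Since $\theta\to\infty$ and $\sum_{j>R}x_j^4\le R^{-1/3}$ on $\Omega$, formula (10) gives
$$Y(\kappa)\to Y_x(\kappa)=\kappa^2\Big(\tau(x)+\sum_j\frac{x_j^3}{1+\kappa x_j}\Big).$$
Lemmas 6 and 7 pass to subsequential limits, with $Y_x$ in place of $Y$. In particular, $w(+\infty)=-\infty$ almost surely. By (3), all these properties of $w$, other than the precise estimates of Lemma 7, survive the deletion of finitely many terms $\lambda_j\xi_j\xi_j^T$.

**Lemma 8 (adding finitely many spikes).** Let $A_n^0$ be random symmetric matrices whose largest eigenvalues are tight from above. Suppose $w_n^0\Rightarrow w^0$, with $w^0(+\infty)=-\infty$ almost surely. Add $r$ independent Gaussian terms as in (4), with $S_n\to S$. Then $(w_n^0,\mathcal G_n,w_n,V_n)$ converges in law. The limit satisfies (5), with
$$\mathcal G(\zeta)=w^0(\zeta)I+\sum_i\frac{\eta_i\eta_i^T-I}{\zeta-a_i^0}+\sqrt\beta\,B.\tag{19}$$
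Here $a_i^0$ and $\beta$ are the parameters of $w^0$ in (18). The standard Gaussian vectors $\eta_i\in\mathbb R^r$ and the GOE matrix $B$ are independent of each other and of $w^0$.

This is a matrix form of the Airy–Green function of [11], with an extra Gaussian term.

*Proof.* By Skorokhod representation and conditioning, we may assume that $w_n^0\to w^0$ deterministically, with poles bounded above. In an eigenbasis of $A_n^0$,
$$\mathcal G_n-w_n^0I=\sum_i\frac{\eta_i\eta_i^T-I}{\zeta-a_{i,n}^0}.$$
Choose a large $L$ such that $-L$ is not a pole of $w^0$. The terms with $a_{i,n}^0>-L$ converge. For $a<-L$,
$$\frac1{\zeta-a}=\frac{1+O_\zeta(1/L)}{|\mathrm i-a|}.$$
The weights $|\mathrm i-a_{i,n}^0|^{-1}$ of the remaining terms are at most $1/L$. Since $\Im w_n^0(\mathrm i)$ converges, the sum of their squares tends to $\beta$ as first $n$ and then $L$ tends to infinity. Lindeberg's theorem gives the term $\sqrt\beta B$.

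In the limit,
$$\Im\mathcal G(\zeta)=-\Im\zeta\,\Big(\beta I+\sum_i\frac{\eta_i\eta_i^T}{|\zeta-a_i^0|^2}\Big).$$
Since $w^0(+\infty)=-\infty$, either $\beta>0$ or there are infinitely many poles. So $\Im\mathcal G$ is almost surely negative definite. If $u=S\mathcal Gu$, then $u^*\mathcal Gu$ is real, which forces $u=0$. Thus $I-S\mathcal G$ is invertible, and the continuous mapping theorem applies to (5). ∎

**Lemma 9 (white noise).** If $\Sigma$ is scalar and $\min(n,p)\to\infty$, then $w$ converges in law to a function $\mathfrak w$ that does not depend on the aspect ratio. Its poles form the Airy$_1$ process, and $\mathfrak w(\zeta)+\sqrt\zeta\to0$ in probability as $\zeta\to+\infty$.

*Proof.* Every subsequential limit has Airy$_1$ poles, by the white Wishart theorem. Here $x=0$, so $Y_x(\kappa)=\kappa^2$. Lemma 7 with $h=\kappa^{-1/2}$ and $s=\kappa^{1/4}$ gives the asymptotics.

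Couple two subsequential limits so that their poles coincide. By (18), their difference is affine. It tends to zero in probability at $+\infty$, so it vanishes. ∎

For $x\in\Omega$ and $r\ge\max(k,1)$, put
$$e_r=\sum_{j\le r}x_j,\qquad d_r=\sum_{j\le r}x_j^2,\qquad \tau_r=1-\sum_{j\le r}x_j^3,$$
and define
$$w^0_{x,r}(\zeta)=\begin{cases}\dfrac{d_r}{2\tau_r}+\tau_r^{-1/3}\,\mathfrak w\Big(\tau_r^{-1/3}\Big(\zeta+e_r+\dfrac{d_r^2}{4\tau_r}\Big)\Big),&\tau(x)>0,\\[3mm]-(\zeta+e_r)/d_r,&\tau(x)=0.\end{cases}\tag{20}$$
Apply (19) and (5) to this function, with $S=\operatorname{diag}(x_1,\dots,x_r)$. Let $H_{x,r}$ consist of the resulting $w$ and the leading $k\times k$ block of $V$. Let $H_n=(w,V)$ be the corresponding pair for the matrix (1).

**Proposition 10.** As $r\to\infty$, $H_{x,r}$ converges in law to a limit $H_x$. If $x_{r+1}=0$, then $H_x$ has the law of $H_{x,r}$. Whenever $n\to\infty$ and $x(n,\Sigma_n)\to x$, we have $H_n\Rightarrow H_x$.

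*Proof.* First, every $x$ is such a limit. Any $n$ and any finite positive list $(b_j)$ arise from a covariance: take $\theta=(n/\sum b_j^2)^{1/2}$ and $\lambda_j=b_j/(1+\theta b_j)$. Use the list $x_1,\dots,x_R$ together with $R$ copies of $(\tau(x)/R)^{1/3}$, discarding zeros. Let $R\to\infty$ slowly with $n$. Then $\sigma\to1$, and the sorted list converges to $x$.

Now fix any sequence with $x(n,\Sigma_n)\to x$. Deleting the first $k$ spikes and applying Lemma 8 along subsequences shows that $H_n$ is tight. Consider test functions
$$F=\phi(H(\zeta_1),\dots,H(\zeta_m)),\qquad \zeta_1=\mathrm i,\quad \phi\in C_c^\infty.$$
They are admissible, and they determine laws. It suffices to show that
$$\limsup_n|\mathbb EF(H_n)-\mathbb EF(H_{x,r})|\le C_F\begin{cases}x_{r+1},&\tau(x)>0,\\ \tau_r,&\tau(x)=0,\end{cases}\tag{21}$$
since the right side tends to zero with $r$ and vanishes if $x_{r+1}=0$.

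We apply Proposition 5 conditionally on $\xi_1,\dots,\xi_r$, taking $U$ to be the first $k$ columns of $\Xi\Delta$. Write $d_{r,n}$ and $e_{r,n}$ for the finite-$n$ versions of $d_r$ and $e_r$.

*Case $\tau(x)>0$.* We have $n/\theta^2\to\infty$. Otherwise, along a subsequence, $n/\theta^3\to0$ and $\sum_{j>R}x_j(n,\Sigma_n)^3=O(R^{-1/3})$, which forces $\tau(x)=0$.

Hence $P_2\to\infty$, so the model $\Sigma^*$ has $N\to\infty$ and $\bar x\to0$. By (9), replacing $\Sigma_n$ with $\Sigma^*$ costs at most $C_Fx_{r+1}$ in the limit.

Delete the $r$ spikes from $\Sigma^*$, and let $Z_0,\theta_0,\mu_0,\sigma_0$ belong to the remaining white model. Then
$$Z_0(\theta-\kappa)-\mu^*=\kappa^2\Big(\frac{N\bar x^3}{1+\kappa\bar x}+\frac{n/\theta^3}{1-\kappa/\theta}\Big)+d_{r,n}\kappa-e_{r,n}.$$
This converges to $\tau_r\kappa^2+d_r\kappa-e_r$, locally uniformly with all derivatives. Since $\sigma_0^3=Z_0''(\theta_0)/2$, we obtain
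$$\theta_0-\theta\to\frac{d_r}{2\tau_r},\qquad \mu_0-\mu^*\to-e_r-\frac{d_r^2}{4\tau_r},\qquad \sigma_0^3\to\tau_r.$$
Lemma 9 gives the first line of (20), and Lemma 8 restores the spikes. This proves (21).

*Case $\tau(x)=0$.* Here $n/\theta^3\to0$, and we may assume $\tau_r<1/2$. Replace $(x_j)_{j>r}$ by $N$ copies of $(P_2/N)^{1/2}$, and let $N\to\infty$ with $n$ fixed. By Proposition 5, the cost is at most $C_FP_3$, and $\limsup P_3\le\tau_r$. By the central limit theorem, the matrix without its $r$ spikes becomes
$$A^0=\sqrt{P_2}\,B_n-(n/\theta+\theta P_2+e_{r,n})I,$$
where $B_n$ is an $n\times n$ GOE matrix.

For large $n$ and $N$, the approximating Wishart models have scale between $1/2$ and $2$. So Lemma 6, (16) and (3) show that $w^0$ is tight and that the top eigenvalue of $A^0$ is tight from above.

Fix $\zeta$, and let $f=\phi(w^0(\zeta))$ with $\phi\in C_c^\infty(\mathbb C)$. Write $G=G^0(\zeta)$. Gaussian integration by parts gives
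$$\mathbb E\big[f\operatorname{Tr}(\sqrt{P_2}B_nG)\big]=P_2\,\mathbb E\big[f(\operatorname{Tr}G)^2+f\operatorname{Tr}G^2+2Df[G]\big].$$
On the support of $f$, the norm $\|G\|_{HS}$ is bounded, so the last two terms in the brackets are bounded. Substitute $\operatorname{Tr}G=\theta+w^0$ and
$$\operatorname{Tr}(\sqrt{P_2}B_nG)=(\zeta+n/\theta+\theta P_2+e_{r,n})\operatorname{Tr}G-n.$$
Divide by $\theta$ and use $n/\theta^2-P_2=d_{r,n}$. The result is
$$\mathbb E\Big[f\Big(d_{r,n}w^0+(\zeta+e_{r,n})\Big(1+\frac{w^0}\theta\Big)-\frac{P_2}\theta(w^0)^2\Big)\Big]=O(P_2/\theta).$$
Since $P_2/\theta\le n/\theta^3\to0$, every subsequential limit satisfies $\mathbb E[\phi(w^0)(d_rw^0+\zeta+e_r)]=0$ for all $\phi$. This gives the second line of (20). Lemma 8 again proves (21). ∎

## 7. Proofs of Theorem 2, Corollary 3 and the variance lower bound

### Theorem 2

Let $\mathfrak a_i$ be the poles of the first component of $H_x$. We first show that they are simple and that there are $\nu(x)$ of them.

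Consider one step of Lemma 8, with $r=1$ and $S=s>0$, and write $g=\mathcal G$. The function $g$ has a simple pole at each distinct pole of $w^0$, and $g'<0$ elsewhere on the real line. Also $g(+\infty)=-\infty$, because $g$ is eventually decreasing and the conditional variance of $g-w^0$ stays bounded. From
$$w=w^0+\partial_\zeta\log(1-sg)$$
we obtain three facts.

1. Each old pole loses one unit of multiplicity. The new poles are the solutions of $g=1/s$, and they are simple.
2. An infinite set of poles stays infinite. If there are finitely many, then $\beta>0$ and $g(-\infty)=+\infty$, so their number increases by exactly one.
3. The largest pole of $w$ is the unique solution of $g=1/s$ to the right of all poles of $w^0$.

If $x$ has finite support, add its spikes one at a time to the reference matrices of Proposition 10. The starting function (20) has infinitely many simple poles if $\tau(x)>0$, and none if $\tau(x)=0$. Both claims follow.

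If $x$ has infinite support, let $w^{[r]}$ be the limit after deleting the first $r$ spikes. We take these limits jointly along a subsequence. Fact 2 shows that $w$ has at least $r$ poles for every $r$. By fact 1, a multiple pole $a$ of $w$ would have multiplicity at least $r+2$ in $w^{[r]}$. But deleting spikes lowers eigenvalues, so this multiplicity is at most the finite number of poles of $w$ in $[a,\infty)$. Letting $r\to\infty$ gives a contradiction.

Proposition 10 and Lemma 6 now give convergence of the ordered eigenvalues. Because the limiting poles are simple, the individual residues of $V$ converge too. By (6) and $\mu\to\infty$, the limiting residues have the form $\Psi_i\Psi_i^T$, and the overlaps converge as stated. This defines $\mathbb A_x$. The special cases listed after Theorem 2 follow from (5), (19) and (20).

If $x=0$, then $F_x$ is the Tracy–Widom distribution function, which is continuous. If $x_1>0$, delete the first spike. By fact 3, $\mathfrak a_1=t$ requires $g(t)=1/x_1$. Given $w^0$, the variable $g(t)$ has no atoms, so $F_x$ is continuous.

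Finally, delete only the $j$th spike, so that $V_{jj}=g/(1-x_jg)$. If $x_j=0$, then $\Psi_{1j}^2$ has law $\chi_1^2$. Otherwise,
$$\Psi_{1j}^2=-\frac1{x_j^2\,g'(\mathfrak a_1)}>0.\qquad∎$$

### Corollary 3

Every $x$ is attained as a limit, so Theorem 2 and a diagonal argument show that $x\mapsto F_x$ is weakly continuous. Each $F_x$ is continuous, so this map is also continuous in the supremum norm.

If either assertion of the corollary failed along a sequence, compactness of $\Omega$ would give a subsequence with $x(n,\Sigma_n)\to x$. This would contradict Theorem 2. ∎

### The variance lower bound

The same compactness argument, with Fatou's lemma, gives $\operatorname{Var}a_1\ge c$ for all $n$ above a universal $n_0$.

For smaller $n$, let $u$ and $u^0$ be top unit eigenvectors of $M$ and $M-\lambda_j\xi_j\xi_j^T$, with $u^0$ independent of $\xi_j$. The variational principle gives $\langle u,\xi_j\rangle^2\ge\langle u^0,\xi_j\rangle^2$. Integrating by parts,
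$$\operatorname{Cov}(\ell_1,|\xi_j|^2)=2\lambda_j\,\mathbb E\langle u,\xi_j\rangle^2\ge2\lambda_j.$$
The variables $|\xi_j|^2$ are independent with variance $2n$. Bessel's inequality gives
$$\operatorname{Var}\ell_1\ge\frac2n\sum_j\lambda_j^2\ge\frac2{\theta^2(1+\theta)^2}.$$
Since $\theta\le2\sqrt{n_0}$, this completes the proof of Theorem 1. ∎

## 8. Proof of Theorem 4

Sufficiency is the case $x=0$ of Theorem 2.

For necessity, suppose that Airy$_1$ convergence holds, but that $x(n,\Sigma_n)\to x$ along a subsequence, with $x_1>0$. The law $F_x$ is nondegenerate. By convergence of types, $(\mathfrak a_i)$ is an Airy$_1$ process multiplied by some $\gamma>0$ and shifted by some real $b$. Hence
$$-\log\mathbb P(\mathfrak a_1>t)\sim\tfrac23(t/\gamma)^{3/2}.\tag{22}$$

*Suppose $\tau(x)=0$.* Then $Y_x(\kappa)=o(\kappa^2)$. Lemma 6, on the interval $[\theta-2h,\theta]$, gives
$$\mathbb P(\mathfrak a_1>t)\le3\exp\big(-h(t-Y_x(2h))/2\big).$$
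Taking $h=L\sqrt t$ with $L$ large contradicts (22).

*Suppose $\tau(x)>0$.* Then $Y_x(\kappa)\ge\tau(x)\kappa^2$. By Lemma 7 with $h=1$ and $s=\kappa$, we have $w(Y_x(\kappa)-2\kappa)\ge-\kappa-4$ with probability tending to one. Thus $\beta=0$ almost surely.

Couple $w$ and $\gamma^{-1}\mathfrak w((\cdot-b)/\gamma)$ so that their poles coincide. By (18), they differ by a random constant. Therefore $w(t)/\sqrt t\to-\gamma^{-3/2}$ in probability.

By (3), the same holds for the function $w^0$ obtained by deleting the first spike. In particular, $w^0$ has $\beta=0$ and infinitely many poles. By (19),
$$g(t)=w^0(t)+\frac{\eta_1^2-1}{t-a_1^0}+\rho(t),$$
where $\rho(t)\to0$ in probability and $\eta_1$ is independent of $(w^0,\rho)$. If $t>a_1^0$ and $g(t)>1/x_1$, then $\mathfrak a_1>t$ by fact 3. So for every $\varepsilon>0$ and all large $t$,
$$\mathbb P(\mathfrak a_1>t)\ge\tfrac12\,\mathbb P\big(\eta_1^2\ge(1+\varepsilon)(t/\gamma)^{3/2}\big)=\exp\Big(-\Big(\frac{1+\varepsilon}2+o(1)\Big)(t/\gamma)^{3/2}\Big).$$
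Since $\frac12<\frac23$, this contradicts (22). ∎

## References

1. B. Nadler, Finite sample approximation results for principal component analysis: a matrix perturbation approach, *Ann. Statist.* 36 (2008).
2. N. El Karoui, Tracy–Widom limit for the largest eigenvalue of a large class of complex sample covariance matrices, *Ann. Probab.* 35 (2007).
3. T. W. Anderson, Asymptotic theory for principal component analysis, *Ann. Math. Statist.* 34 (1963).
4. I. M. Johnstone, On the distribution of the largest eigenvalue in principal components analysis, *Ann. Statist.* 29 (2001).
5. J. Ramírez, B. Rider, B. Virág, Beta ensembles, stochastic Airy spectrum, and a diffusion, *J. Amer. Math. Soc.* 24 (2011).
6. J. O. Lee, K. Schnelli, Tracy–Widom distribution for the largest eigenvalue of real sample covariance matrices with general population, *Ann. Appl. Probab.* 26 (2016).
7. A. Knowles, J. Yin, Anisotropic local laws for random matrices, *Probab. Theory Related Fields* 169 (2017).
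8. G. Chen, X. Lyu, Tracy–Widom law for sample covariance matrices under quadratic form concentration, arXiv:2610.41416.
9. J. Baik, G. Ben Arous, S. Péché, Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices, *Ann. Probab.* 33 (2005).
10. A. Bloemendal, B. Virág, Limits of spiked random matrices I, *Probab. Theory Related Fields* 156 (2013); II, *Ann. Probab.* 44 (2016).
11. A. Bykhovskaya, V. Gorin, S. Sodin, How weak are weak factors? Uniform inference for signal strength in signal plus noise models, arXiv:2507.18554.
12. D. Paul, Asymptotics of sample eigenstructure for a large dimensional spiked covariance model, *Statist. Sinica* 17 (2007).
13. A. Bloemendal, A. Knowles, H.-T. Yau, J. Yin, On the principal components of sample covariance matrices, *Probab. Theory Related Fields* 164 (2016).
14. Z. Bao, D. Wang, Y. Zhu, Eigenvector distribution of random matrices under critical finite-rank deformations, arXiv:2605.30779.
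15. E. Dimitrov, Airy wanderer line ensembles, arXiv:2408.08445.
16. V. Koltchinskii, K. Lounici, Concentration inequalities and moment bounds for sample covariance operators, *Bernoulli* 23 (2017).
17. Q. Han, Exact bounds for some quadratic empirical processes with applications, arXiv:2207.13594.
18. A. Bandeira, G. Cipolloni, D. Schröder, R. van Handel, Matrix concentration inequalities and free probability II, arXiv:2406.11453.
19. E. Emrah, C. Janjigian, T. Seppäläinen, Right-tail moderate deviations in the exponential last-passage percolation, preprint (2020).
20. A. Guionnet, J. Husson, Large deviations for the largest eigenvalue of Rademacher matrices, *Ann. Probab.* 48 (2020).
21. M. Yamazato, Unimodality of infinitely divisible distribution functions of class L, *Ann. Probab.* 6 (1978).
22. N. L. Johnson, C. A. Rogers, The moment problem for unimodal distributions, *Ann. Math. Statist.* 22 (1951).
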